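\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\qed}{\hfill$\Box$}

\begin{document}

\title{First--Order Transition of the $RP^{N-1}$ and $CP^{N-1}$ Lattice Models from a Spherical Point of View}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The nearest--neighbor $RP^{N-1}$ and $CP^{N-1}$ models with the standard quartic action are shown to have a first--order transition on $\mathbb{Z}^d$, for every $d\ge 2$ and all sufficiently large $N$. In $d=2$ this disproves a conjecture of Sokal and Starinets. In $d\ge3$ the same transition separates exponential decay at all higher temperatures from long--range order at all lower ones, and the order parameter jumps. The proofs start from the Legendre transform that solves the model at $N=\infty$. We show that it satisfies the second Griffiths inequality on every graph, which excludes inhomogeneous saddle points and gives a surface tension. The homogeneous problem is governed by a Pick function, and reflection positivity carries the conclusions to finite $N$.
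\end{abstract}

\section{Introduction and Statement of Results}

This work concerns lattice $\sigma$--models whose spins are lines in $\mathbb{R}^N$ or $\mathbb{C}^N$. We decide whether the first--order transition of their $N=\infty$ solution survives at large finite $N$.

\head{Motivation.} The real model with $N=3$ is the Lebwohl--Lasher model of a nematic liquid crystal \cite{LL}. The complex one is the usual lattice version of the $CP^{N-1}$ field theory. If the saddle point is assumed to be translation invariant, both have a first--order transition at $N=\infty$ for $d\ge2$ \cite{KZ,SS}.

The meaning of this calculation has been disputed. Sokal and Starinets \cite{SS} found that the $N=\infty$ solution has transitions even in $d=1$, where none exists at finite $N$. They conjectured that the two--dimensional transition is also an artifact of the limit. Tchernyshyov and Sondhi \cite{TS} argued heuristically that it persists. In $d=3$, simulations indicate a discontinuous transition, although the large--$N$ continuum theory has a continuous one \cite{PV}.

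The existing proofs of a first--order transition change either the interaction or the dimension. Van Enter and Shlosman \cite{ES} raise the bond energy to a high power. Biskup and Chayes \cite{BC} take $d$ large, and with Crawford \cite{BCC} they treat spread--out couplings. Long--range order in $d\ge3$ follows from the infrared bound \cite{AZ}, but in the normalization below that argument needs $\beta$ of order $N$. To our knowledge, no first--order transition has been proved for the standard action in $d=2$ or $d=3$, for any $N$.

Our interest in the $N=\infty$ limit comes from Marchetti, Conti and Guidi \cite{MCG}. They make the hierarchical $O(N)$ model explicit at $N=\infty$ by a Legendre transformation, and extract its global behavior from a function of the Pick class. In Watanabe's work \cite{W}, on which theirs builds, reflection positivity links $N=\infty$ to finite $N$. Tools of similar kinds appear below on $\mathbb{Z}^d$. The difficulty here is that the conjugate variables live on bonds and may vary in space.

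\head{The model.} Let $\mathbb{K}=\mathbb{R}$ and $n=N$, or $\mathbb{K}=\mathbb{C}$ and $n=2N$. Let $T$ be the torus $(\mathbb{Z}/L\mathbb{Z})^d$, where $L\ge8$ is a power of $2$, and put $V=L^d$. Each site carries a unit vector $s_x\in\mathbb{K}^N$, and $d\sigma$ is the product of the uniform probability measures. For a bond $b=xy$ write $c_b=s_x^*s_y$ and $t_b=|c_b|$. For an event $A$ set
\begin{equation}\label{model}
Z_\beta(A)=\int_A\exp\Big(n\beta\sum_b t_b^2\Big)d\sigma,\qquad \PP_L(A)=\frac{Z_\beta(A)}{Z_\beta},
\end{equation}
where $Z_\beta$ is the integral over all configurations. Expectations are denoted by $\langle\cdot\rangle_L$. With the projectors $P_x=s_xs_x^*$ we have $t_{xy}^2=\tr P_xP_y$.

\head{Thermodynamical functions.} The pressure $p_N(\beta)=\lim_L(ndV)^{-1}\ln Z_\beta$ is convex, and its derivative is the mean of $t_b^2$. Order is measured by
\[
\Gamma_L(x)=\langle\tr P_0P_x\rangle_L-\frac1N,\qquad M_Q=\frac1{|Q|}\sum_{x\in Q}P_x\quad(Q\subset T).
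\]
The largest eigenvalue $\|M_T\|$ is the order parameter. It equals $1/N$ for an isotropic matrix.

\head{Results.} Theorems \ref{energy} and \ref{order} may be summarized as follows. For $d\ge2$ there are constants $\beta_*,t_*>0$ and points $\beta_N\to\beta_*$ such that, as $N\to\infty$,
\[
p_N'(\beta_N-)=o(1),\qquad p_N'(\beta_N+)\ge t_*^2-o(1).
\]
Correlations decay exponentially for every $\beta<\beta_N$. For $d\ge3$,
\[
\liminf_{L\to\infty}\langle\|M_T\|\rangle_L\ \begin{cases}=1/N&\text{if }\beta<\beta_N,\\ \ge m(\beta)-o(1)&\text{if }\beta>\beta_N,\end{cases}
\]
with an explicit function $m(\beta)>0.24$. In $d=3$ the constants are $\beta_*\approx0.367$, $t_*\approx0.65$ and $m(\beta_*)\approx0.47$.

\head{Outline.} Section \ref{GI} proves a Griffiths inequality at $N=\infty$ and derives a surface tension from it. Section \ref{HP} solves the homogeneous problem. Sections \ref{DE} and \ref{OP} treat the energy and the order parameter at finite $N$. Section \ref{CR} contains final remarks.

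\section{Griffiths Inequality in the Spherical Limit}\label{GI}

\noindent\textbf{The Legendre transform.} Let $J$ be a symmetric matrix on a finite vertex set, with zero diagonal and nonnegative entries. With $\Lambda=\operatorname{diag}(\lambda_x)$, define
\begin{equation}\label{F}
F(J)=\min_{\Lambda:\ \Lambda-J>0}\Big\{\frac12\sum_x(\lambda_x-1)-\frac12\ln\det(\Lambda-J)\Big\}.
\end{equation}
This is the $N=\infty$ free energy of the $O(N)$ model with couplings $J$. The function minimized is strictly convex in $\Lambda$, and diverges at the boundary of its domain and at infinity. Its minimizer is characterized by
\[
C_{xx}=1\ \text{ for all }x,\qquad C=(\Lambda-J)^{-1}.
\]
The Hessian in $\lambda$ is $\frac12(C_{xy}^2)$, which is positive definite. So $\Lambda$ is smooth in $J$. Moreover $F$ is convex, and
\begin{equation}\label{basic}
\frac{\partial F}{\partial J_{xy}}=C_{xy}\in[0,1],\qquad \lambda_x=1+\sum_yJ_{xy}C_{xy}.
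\end{equation}
Nonnegativity follows from the expansion of $C_{xy}$ over walks from $x$ to $y$, with a factor $J$ for each step and $1/\lambda$ for each visit. By the Schur complement formula, for $x,v\ne u$,
\begin{equation}\label{killed}
C_{xv}-C_{xu}C_{uv}=\text{the sum over the walks from $x$ to $v$ that avoid $u$.}
\end{equation}

\head{Main result.} On the torus, $J=(J_b)$ is supported on bonds. Let $f_L(j)=F(j\mathbf 1)/V$ be the free energy per site for constant couplings $j$. For a plaquette $\square$ put
\[
\Theta_\square(J)=\frac14\sum_{b\in\square}J_b^{20}-\prod_{b\in\square}J_b^5 .
\]
This is nonnegative, and it vanishes only when the four couplings are equal.

\begin{theorem}\label{griffiths}
(a) On every finite vertex set, $\partial^2F/\partial J_{xy}\partial J_{uv}\ge0$.

(b) For $d\ge2$ and $J_0>0$ there is $\kappa>0$, independent of $L$, such that for all couplings $0\le J_b\le J_0$ on $T$,
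\begin{equation}\label{tension}
F(J)\le\frac1d\sum_bf_L(J_b)-\kappa\sum_\square\Theta_\square(J).
\end{equation}
\end{theorem}

\begin{remark}
Part (a) is the second Griffiths inequality at $N=\infty$. For $N=1,2$ the inequality is classical \cite{Gi}. Part (a) is closely related to Chen's theorem \cite{Ch} that Hadamard powers of inverse $M$--matrices are inverse $M$--matrices. We give a direct proof, because (b) needs the quantitative form (\ref{lower}).
\end{remark}

\noindent\textbf{Proof of (a).} Fix $u\ne v$. Put $K=\partial C/\partial J_{uv}$ and $\ell_x=\frac12\partial\lambda_x/\partial J_{uv}$. We must show $K_{xy}\ge0$. Differentiating the inverse matrix gives
\begin{equation}\label{K}
K_{xy}=C_{xu}C_{yv}+C_{xv}C_{yu}-2B_{xy},\qquad B_{xy}=\sum_aC_{xa}\ell_aC_{ay}.
\end{equation}
Differentiating $C_{xx}=1$ and (\ref{basic}) gives
\begin{equation}\label{ell}
B_{xx}=C_{xu}C_{xv},\qquad 2\ell_x=(\delta_{xu}+\delta_{xv})C_{uv}+\sum_yJ_{xy}K_{xy}.
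\end{equation}

Suppose that $\ell\ge0$. Then $0\le B_{xy}\le\sqrt{B_{xx}B_{yy}}\le1$. Keeping one term of the Cauchy--Binet formula, we get
\[
2\big(\sqrt{B_{xx}B_{yy}}-B_{xy}\big)\ge B_{xx}B_{yy}-B_{xy}^2\ge\ell_x\ell_y(1-C_{xy}^2)^2 .
\]
Together with (\ref{K}) and (\ref{ell}), this yields
\begin{equation}\label{lower}
K_{xy}\ge\big(\sqrt{C_{xu}C_{yv}}-\sqrt{C_{xv}C_{yu}}\big)^2+\ell_x\ell_y(1-C_{xy}^2)^2 .
\end{equation}
It therefore suffices to prove $\ell\ge0$. By continuity we may assume that all off--diagonal entries of $J$ are positive.

Under this assumption, $\ell\ge0$ implies $\ell>0$. Indeed, $K\ge0$ by (\ref{lower}), so $\ell_u,\ell_v\ge C_{uv}/2>0$. For any other $x$ we have $2\ell_x\ge J_{xu}K_{xu}$, and $K_{xu}>0$ by (\ref{lower}) and (\ref{killed}).

Now follow the couplings $\theta J$ for $0<\theta\le1$. The set of $\theta$ for which $\ell>0$ is open, and we have just seen that it is closed. For small $\theta$ we have $C=I+\theta J+O(\theta^2)$. The first equation in (\ref{ell}) then gives
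\[
\ell_u,\ \ell_v=\theta J_{uv}+O(\theta^2),\qquad \ell_x=\theta^2J_{xu}J_{xv}+O(\theta^3)\quad(x\ne u,v).
\]
So the set is nonempty, and it contains $\theta=1$. \qed

\head{Proof of (b).} By (\ref{basic}), $\lambda_x\le\bar\lambda:=1+2dJ_0$. Let $u,v,y,x$ be the vertices of a plaquette in cyclic order, and let $K$ be as above. Apply (\ref{lower}), the inequality $(\sqrt a-\sqrt{a'})^2\ge(a-a')^2/4$ on $[0,1]$, and (\ref{killed}) with the single walk around the plaquette. This gives
\[
K_{xu}\ge\frac{(J_{xy}J_{yv})^2}{4\bar\lambda^6},\qquad K_{yv}\ge\frac{(J_{xy}J_{xu})^2}{4\bar\lambda^6}.
\]
Also $1-C_{xy}^2\ge1/\bar\lambda$ by (\ref{killed}). For the opposite bond, (\ref{lower}) and (\ref{ell}) give
\[
K_{xy}\ge\frac{J_{xu}K_{xu}\,J_{yv}K_{yv}}{4\bar\lambda^2}\ge\frac{J_{xy}^4J_{xu}^3J_{yv}^3}{64\,\bar\lambda^{14}} .
\]
Two distinct bonds share at most one plaquette. Hence, for small $\kappa=\kappa(d,J_0)$, all mixed second derivatives of
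\[
\tilde F(J)=F(J)-\kappa\sum_\square\prod_{b\in\square}J_b^5
\]
are nonnegative on $[0,J_0]^{dV}$. Consequently
\[
\tilde F(J)+\tilde F(J')\le\tilde F(J\wedge J')+\tilde F(J\vee J').
\]

We finish with Lorentz's rearrangement argument \cite{Lo}. List the images of $J$ under all automorphisms of $T$. They have the same value of $\tilde F$. Sort the list in every coordinate at once, by repeatedly replacing a pair by its minimum and its maximum. The sum of $\tilde F$ over the list does not decrease. The automorphisms act transitively on bonds, so the sorted list consists of the constant vectors $J_b\mathbf 1$, with equal multiplicities. Thus
\[
\tilde F(J)\le\frac1{dV}\sum_b\tilde F(J_b\mathbf 1),
\]
which is (\ref{tension}). \qed

\section{The Homogeneous Problem}\label{HP}

\noindent\textbf{Infinite volume.} Let $\E(k)=2\sum_i(1-\cos k_i)$, and let $dk$ be normalized Lebesgue measure on $[-\pi,\pi]^d$. Uniformly on bounded intervals,
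\begin{equation}\label{f}
f_L(j)\to f(j)=\min_{\mu\ge0}\Big\{\frac{2dj+\mu-1}2-\frac12\int\ln(j\E+\mu)\,dk\Big\}.
\end{equation}
Indeed, the minimizer in (\ref{F}) is a constant $\lambda=2dj+\mu$ with $0<\mu\le1$. Increasing $\mu$ by $\mu_0$ costs at most $\mu_0/2$ per site, and for $\mu\ge\mu_0$ the Riemann sums converge uniformly. Uniformity in $j$ follows from $0\le f_L'\le d$.

Introduce, for $0<z<1$,
\[
G(z)=\int\frac{dk}{1-z(1-\E/2d)},\qquad r=1-\frac1G,\qquad \zeta=\frac{z^2}{2d},
\]
and let $g=\int dk/\E=G(1)/2d$, which is infinite for $d=2$. For $0<j<g$ the minimum in (\ref{f}) is at $\lambda=G(z)$, where $j=zG(z)/2d$. For $j\ge g$ it is at $\mu=0$. The continuous nondecreasing function $\tau=f'/d$ therefore satisfies
\begin{equation}\label{tau}
\frac{\tau(j)}j=\frac{r(1-r)}\zeta\quad(j<g),\qquad \tau(j)=1-\frac1{2dj}\quad(j\ge g).
\end{equation}

For $d\ge3$ we have $G(1)<1.52$. In $d=3$ this is Watson's integral \cite{Wt}. For larger $d$ it follows from Jensen's inequality, since $\E/2d$ is the average of the three--dimensional expressions over all triples of coordinates. In particular, $r<2/5$ and $dg<0.76$ for $d\ge3$.

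\head{Main result.} For $\beta>0$ define
\[
\varphi_\beta(t)=\frac{f(2\beta t)}d-\beta t^2,\qquad p_\infty(\beta)=\max_{t\ge0}\varphi_\beta(t).
\]
A positive maximizer satisfies $t=\tau(2\beta t)\le1$.

\begin{proposition}\label{hom}
(a) For $d\ge2$ there are $\beta_*\in(0,\frac12)$ and $t_*>0$ with the following properties. For $\beta<\beta_*$ the only maximizer of $\varphi_\beta$ is $0$. For $\beta>\beta_*$, the point $0$ is not a maximizer. At $\beta_*$ both $0$ and $t_*$ are maximizers. For every $\beta$, all positive maximizers are at least $t_*$.

(b) For $d\ge3$ we have $\beta_*>1/d$, and for $\beta\ge\beta_*$ the only positive maximizer is
\[
t_+(\beta)=\frac12\Big(1+\sqrt{1-\frac1{d\beta}}\Big).
\]
\end{proposition}

For $d\ge3$ and $\beta>1/d$ we define the condensate by
\begin{equation}\label{m}
m(\beta)=1-\frac g{2\beta t_+(\beta)}>1-dg>0.24 .
\end{equation}

\head{Continued fraction.} As a function of $\zeta$, $G$ is the moment generating series of a probability measure on $[0,2d]$. It is thus a Pick function, and it has a Stieltjes continued fraction with positive coefficients \cite{Wa}. Its first steps read
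\begin{equation}\label{cf}
\frac1r=\frac1\zeta-\alpha\omega,\qquad\omega=\frac1{1-\xi},\qquad\xi=\alpha'\zeta+\cdots,
\end{equation}
where $\xi$ is a power series with nonnegative coefficients. The numbers of closed walks of lengths $2,4,6$ on $\mathbb{Z}^d$ are $2d$, $6d(2d-1)$ and $20d(6d^2-9d+4)$. They give
\[
\alpha=\frac{4d-3}{2d},\qquad\alpha'=\frac{24d^2-54d+31}{2d(4d-3)} .
\]
Thus $1<\alpha<2$ for $d\ge2$, and $\alpha,\alpha'\ge3/2$ for $d\ge3$.

\head{Proof of (a).} By (\ref{tau}) and (\ref{cf}), $\tau/j=(1+\alpha\omega r)(1-r)$. Since $\alpha>1$ and $\omega\ge1$, this tends to $1$ from above as $j\downarrow0$. So $f(j)/(dj^2)$ tends to $\frac12$ from above at $0$. It tends to $0$ at infinity, because $f(j)\le dj$.

Its supremum therefore exceeds $\frac12$ and is attained on a compact subset of $(0,\infty)$. Call the supremum $1/(4\beta_*)$, let $j_*$ be the least point where it is attained, and put $t_*=j_*/(2\beta_*)=\tau(j_*)$.

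In the variable $j=2\beta t$ we are maximizing $f(j)/d-j^2/(4\beta)$, so the first three assertions follow. For $\beta>\beta_*$, the value at $j_*$ exceeds the value at any smaller $j$. Hence a maximizer has $j\ge j_*$ and $t=\tau(j)\ge t_*$. \qed

\head{Proof of (b).} We first show that $\tau/j$ is strictly increasing on $(0,g)$. Primes denote $\zeta$--derivatives. From $\zeta\xi'\ge\xi$ we get $\zeta\omega'\ge\omega(\omega-1)$. By (\ref{cf}),
\[
\zeta r'=\frac{r^2}\zeta+\alpha r^2\zeta\omega'\ge r(1+\alpha\omega^2r).
\]
Therefore
\[
\zeta\Big(\frac{r(1-r)}\zeta\Big)'\ge\frac{r^2}\zeta\big[\alpha\omega^2(1-2r)-1\big].
\]

Suppose $r\le1/4$. Since $\xi\ge\alpha'\zeta$,
\[
\omega-1\ge\frac{\alpha'\omega r}{1+\alpha\omega r}\ge\frac{3r/2}{1+2r}\ge r .
\]
So $\alpha\omega^2(1-2r)\ge\frac32(1-3r^2-2r^3)>1$.

Suppose $1/4<r<2/5$, and put $w=6-1/r\in(2,\frac72)$. Since $\zeta\le1/6$, we have $\alpha\omega\ge w$ and $\alpha\omega^2\ge w^2/2$. Now
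\[
\frac{w^2}2(1-2r)-1=\frac{(w-2)(6+2w-w^2)}{2(6-w)}>0 .
\]

This proves the monotonicity on $(0,g)$. By (\ref{tau}), $\tau/j$ continues to increase up to $j=1/d$ and decreases afterwards. The derivative of $f(j)/d-j^2/(4\beta)$ has the sign of $\tau/j-1/(2\beta)$. A positive maximizer therefore has $j>1/d$, that is, $t>\frac12$. It solves $t=1-1/(4d\beta t)$, which forces $\beta>1/d$ and $t=t_+(\beta)$. \qed

\section{Discontinuity of the Energy}\label{DE}

\noindent\textbf{Main result.} Define $\beta_N=\inf\{\beta\ge0:\ p_N'(\beta+)\ge t_*^2/2\}$.

\begin{theorem}\label{energy}
Let $d\ge2$ and $\varepsilon>0$. For all sufficiently large $N$,
\[
|\beta_N-\beta_*|\le\varepsilon,\qquad p_N'(\beta_N-)\le\varepsilon,\qquad p_N'(\beta_N+)\ge t_*^2-\varepsilon .
\]
In particular, the pressure is not differentiable at $\beta_N$.
\end{theorem}

\begin{remark}
The passage from chessboard estimates to coexistence follows Koteck\'y and Shlosman \cite{KS}; see also \cite{BK}. The input specific to this model is (\ref{tension}).
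\end{remark}

Fix $\bar\beta>1$ and consider $\beta\le\bar\beta$. Constants $C$ depend only on $d$ and $\bar\beta$.

\head{Gaussian bounds.} For a Hermitian matrix $W$ on $T$ write $(s,Ws)=\sum W_{xy}s_x^*s_y$. If $W>0$ and $\|W\|\le C$, then
\begin{equation}\label{gauss}
\int e^{-\frac n2(s,Ws)}d\sigma\le n^{CV}\exp\Big(-\frac n2(V+\ln\det W)\Big).
\end{equation}
To see this, note that the Lebesgue integral of $e^{-\frac n2(\phi,W\phi)}$ over $(\mathbb{K}^N)^T$ equals $(2\pi/n)^{nV/2}(\det W)^{-n/2}$. Restrict it to the shells $1\le|\phi_x|\le1+1/n$. Each shell has volume at least $n^{-C}(2\pi e/n)^{n/2}$, by Stirling's formula. Replacing $\phi_x$ by $\phi_x/|\phi_x|$ changes the exponent by at most $CV$. This proves (\ref{gauss}).

Let $q$ be Hermitian with zero diagonal, let $|q|$ be its entrywise modulus, and suppose $\Lambda-|q|>0$. Comparing the walk expansions term by term gives the diamagnetic inequalities
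\begin{equation}\label{dia}
\Lambda-q>0,\quad\det(\Lambda-q)\ge\det(\Lambda-|q|),\quad(\Lambda-q)^{-1}_{xx}\le(\Lambda-|q|)^{-1}_{xx}.
\end{equation}

\begin{lemma}\label{bounds}
Put $\Psi_\beta(t)=F(2\beta t)-\beta\sum_bt_b^2$. For every event $A$,
\begin{equation}\label{upper}
Z_\beta(A)\le n^{CV}\sup_Ae^{n\Psi_\beta(t)} .
\end{equation}
Moreover $Z_\beta\ge\exp\big(ndV(p_\infty(\beta)-o(1))\big)$, where $o(1)\to0$ as $N,L\to\infty$, uniformly in $0<\beta\le\bar\beta$.
\end{lemma}

\noindent\textit{Proof of lemma.} Divide $A$ into at most $n^{CV}$ cells, in each of which every $c_b$ varies by at most $1/n$. In a cell choose one configuration, with bond variables $c_b^0$, and set $q_b=2\beta\overline{c_b^0}$. Then
\begin{equation}\label{square}
\beta|c_b|^2=\operatorname{Re}(q_bc_b)-\frac{|q_b|^2}{4\beta}+\beta\Big|c_b-\frac{\bar q_b}{2\beta}\Big|^2,
\end{equation}
and the last term is at most $\beta/n^2$. Let $\Lambda$ be the minimizer for $F(|q|)$. Then
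\[
2\sum_b\operatorname{Re}(q_bc_b)=\sum_x\lambda_x-(s,(\Lambda-q)s).
\]
Now (\ref{gauss}) and (\ref{dia}) give (\ref{upper}).

For the lower bound take constant couplings $j$, with covariance matrix $(C_{xy})$ as in Section \ref{GI}. Let the $n$ real coordinates of $\phi$ be independent Gaussian fields with this covariance. Use the law of $s_x=\phi_x/|\phi_x|$ in the Gibbs variational principle.

Its entropy relative to $\sigma$ is at most that of $\phi$ relative to independent standard normal variables, which is $-\frac n2\ln\det(C_{xy})$. By the law of large numbers, the mean of $t_b^2$ is at least $C_b^2-o(1)$. By (\ref{basic}), $\frac12\ln\det(C_{xy})=F(j\mathbf 1)-j\sum_bC_b$. Hence
\[
\frac{\ln Z_\beta}n\ge F(j\mathbf 1)+\sum_b\big(\beta C_b^2-jC_b-o(1)\big)\ge V\Big(f_L(j)-\frac{dj^2}{4\beta}-o(1)\Big).
\]
Maximize over $j\le2\beta$ and use (\ref{f}). \qed

\head{Two standard tools.} The first is the chessboard estimate \cite{FILS,B}, which holds because nearest--neighbor measures are reflection positive through planes of sites. Let $R\le L/2$ be a power of $2$, and tile $T$ by translates of the block $[0,R]^d$. Let $A_1,A_2,\dots$ be events in this block, each invariant under its coordinate reflections. The probability that they occur in prescribed distinct blocks is at most $\prod_i\mathfrak z(A_i)$, where
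\[
\mathfrak z(A)=\PP_L(A\text{ occurs in every block})^{(R/L)^d}.
\]
Blocks with $R=1$ are called cubes.

The second is the Peierls argument in the following form. Cubes are $*$--adjacent if they share a vertex.

\begin{lemma}\label{peierls}
For $d\ge2$ there is a constant $K_d$ with the following property. Let $\mathcal D$ be a random set of cubes of $\mathbb{Z}^d$ such that $\PP(S\subset\mathcal D)\le\rho^{|S|}$ for all finite $S$, where $K_d\rho<1$. Then the complement of $\mathcal D$ almost surely has a unique infinite face--connected component, called the sea. For $l\ge0$, the probability that a given cube lies in a $*$--connected set of diameter at least $l$ that avoids the sea is at most $(K_d\rho)^{l+1}$.
\end{lemma}

\noindent\textit{Proof of lemma.} The number of $*$--connected sets of $i$ cubes that contain or surround a given cube grows at most exponentially in $i$. So the $*$--components of $\mathcal D$ are finite, and each cube is surrounded by finitely many of them. The outer $*$--boundary of each is face--connected \cite{Ti} and avoids $\mathcal D$.

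Paths can therefore be diverted around the outermost components, and the cubes that are neither in nor surrounded by a component form the sea. A set as in the statement is contained in one component together with its interior. That component has at least $l+1$ cubes. Summing over the possible components gives the bound. \qed

\head{Proof of Theorem \ref{energy}.} Fix $0<\delta<\min(t_*,\beta_*)/4$. Call a cube \emph{good} if there are $\beta'>0$ with $|\beta'-\beta|<\delta$ and a maximizer $t'$ of $\varphi_{\beta'}$ such that $|t_b-t'|<\delta$ for all its bonds. It has \emph{type 0} if $t'=0$ and \emph{type 1} if $t'>0$. Other cubes are \emph{bad}. Cubes with a common face have a common bond. So by Proposition \ref{hom}, two such good cubes have the same type.

By (\ref{tension}) and (\ref{f}),
\[
\Psi_\beta(t)\le dV\big(p_\infty(\beta)+o(1)\big)-\sum_{\text{cubes}}D_\beta ,
\]
where, with sums over the bonds and plaquettes of one cube,
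\[
D_\beta=2^{1-d}\sum_b\big(p_\infty(\beta)-\varphi_\beta(t_b)\big)+2^{2-d}\kappa\sum_\square\Theta_\square(2\beta t).
\]
This is a continuous nonnegative function. It vanishes only if all $t_b$ in the cube equal one maximizer of $\varphi_\beta$. It therefore has a positive minimum on the compact set of bad pairs $(\beta,t)$ with $\beta_*/2\le\beta\le\bar\beta$. Lemma \ref{bounds} gives, for large $N$ and $L$,
\begin{equation}\label{bad}
\mathfrak z(\text{bad})\le\rho:=e^{-cn},\qquad c=c(d,\delta,\bar\beta)>0 .
\end{equation}
This also holds for $\beta<\beta_*/2$. In that range the bad event is the same as at $\beta_*/2$, and we use $Z_\beta(A)\le Z_{\beta_*/2}(A)$, $Z_\beta\ge1$ and $p_\infty(\beta_*/2)=0$.

A \emph{torus state} is a limit point of $\PP_L$. It is a translation invariant Gibbs measure. Local marginals have equicontinuous densities, so probabilities of all local events converge along the subsequence. In a torus state, all cubes of a finite set $S$ are therefore bad with probability at most $\rho^{|S|}$.

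The same bound holds in almost every ergodic component $\nu$. Indeed, let $X$ be the spatial density of translates of this event. Averaging over $i$ translates gives $\langle X^i\rangle\le\rho^{i|S|}$ for all $i$, so $X\le\rho^{|S|}$ almost surely.

By Lemma \ref{peierls}, $\nu$ has a sea of good cubes. These all have one type, which we call the type of $\nu$. A given cube fails to have this type with probability at most $K_d\rho$. Hence
\[
\nu(t_b^2)\le\delta^2+K_d\rho\quad\text{(type 0)},\qquad \nu(t_b^2)\ge(t_*-\delta)^2(1-K_d\rho)\quad\text{(type 1)}.
\]
For large $N$ these bounds lie on opposite sides of $t_*^2/2$.

Each $\nu$ is a translation invariant Gibbs measure, so its mean energy per bond lies in $[p_N'(\beta-),p_N'(\beta+)]$; see \cite{Ge}. By the definition of $\beta_N$,
\begin{equation}\label{types}
\nu\text{ has type 0 if }\beta<\beta_N,\qquad\nu\text{ has type 1 if }\beta_N<\beta\le\bar\beta .
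\end{equation}
There are no cubes of type 1 at $\beta_*-\delta$, and none of type 0 at $\beta_*+\delta$. So $|\beta_N-\beta_*|\le\delta$. Letting $\beta\uparrow\beta_N$ and $\beta\downarrow\beta_N$ in the energy bounds, and taking $\delta$ small, concludes the proof. \qed

\section{Discontinuity of the Order Parameter}\label{OP}

\noindent\textbf{Main result.} The point $\beta_N$ also marks the end of the isotropic phase.

\begin{theorem}\label{order}
(a) Let $d\ge2$ and let $N$ be sufficiently large. For every $\beta<\beta_N$ and $x\ne0$,
\[
\limsup_{L\to\infty}|\Gamma_L(x)|\le N^2e^{-|x|_\infty},\qquad\lim_{L\to\infty}\langle\|M_T\|\rangle_L=\frac1N .
\]
(b) Let $d\ge3$ and $\varepsilon>0$, and let $N$ be sufficiently large. For every $\beta>\beta_N$,
\[
\liminf_{L\to\infty}\langle\|M_T\|\rangle_L\ge m(\beta)-\varepsilon .
\]
\end{theorem}

\begin{remark}
Since $V^{-1}\sum_x\Gamma_L(x)=\langle\tr M_T^2\rangle_L-1/N$, part (b) gives long--range order in the usual sense.
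\end{remark}

\noindent\textbf{Proof of (a).} We use Wolff's cluster representation \cite{Wo}. Let $u=(1,-1,0,\dots,0)/\sqrt2$. The map $U=I-2uu^*$ exchanges the first two coordinates, and $a_x=|s_x^1|^2-|s_x^2|^2$ is odd under $U$. The symmetry group acts irreducibly on traceless Hermitian matrices, a space of dimension less than $N^2$. Hence $|\Gamma_L(x)|\le N^2|\langle a_0a_x\rangle_L|$.

Let $w(s,s')=\exp(n\beta|s^*s'|^2)$. Given the spins, open each bond $xy$ independently with probability
\[
1-\min\{1,\ w(Us_x,s_y)/w(s_x,s_y)\}.
\]
The joint weight of a closed bond is unchanged when $U$ is applied at either end. That of an open bond is unchanged when $U$ is applied at both ends. So applying $U$ to the open cluster of $0$ preserves the joint law, and
\begin{equation}\label{wolff}
|\Gamma_L(x)|\le N^2\,\PP_L(0\text{ and }x\text{ are joined by an open path}).
\end{equation}

Fix $\beta_*<\beta_1<\beta_2<\frac12$. Take $\delta$ so small that $\beta_*+\delta\le\beta_1$ and $2d\delta\le1-2\beta_2$. Call a cube of type 0 \emph{typical} if $t_b\le n^{-2/5}$ on all its bonds and $|u^*s_x|\le n^{-2/5}$ at all its sites, and \emph{atypical} otherwise.

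Choosing $\Lambda=I$ in (\ref{F}) gives
\[
F(J)\le\frac{\sum_bJ_b^2}{2(1-\|J\|)}\qquad(\|J\|<1).
\]
So $\Psi_{\beta_2}\le0$ when all $t_b\le\delta$. Let $A$ be the event that every cube is atypical. By (\ref{upper}), $Z_{\beta_2}(A)\le n^{CV}$.

Under $\sigma$, a cube is atypical with probability at most $Ce^{-n^{1/5}/4}$, by concentration on the sphere. The torus contains $V/2^d$ cubes with disjoint vertex sets. For $\beta\le\beta_1$, H\"older's inequality gives
\[
Z_\beta(A)\le Z_{\beta_2}(A)^{\beta_1/\beta_2}\,\sigma(A)^{1-\beta_1/\beta_2}\le\big(n^Ce^{-c'n^{1/5}}\big)^V
\]
with $c'>0$. Since $Z_\beta\ge1$, we conclude that $\mathfrak z(\text{atypical})\to0$ as $N\to\infty$.

On a bond of a typical cube, applying $U$ at one end changes $c_b$ by at most $2n^{-4/5}$. It therefore lowers $n\beta t_b^2$ by at most $2n^{-1/5}$. This number bounds the probability that the bond is open.

Let $\mathcal D$ consist of the bad cubes, the atypical cubes, and the typical cubes with an open bond. Any finite set of cubes contains a fraction $2^{-d}$ with disjoint vertex sets. So $\mathcal D$ satisfies the hypothesis of Lemma \ref{peierls} in every torus state, with parameter
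\[
\rho+n^Ce^{-c'n^{1/5}}+(d2^dn^{-1/5})^{2^{-d}}\longrightarrow0 .
\]
For $\beta<\beta_N$ its sea has type 0, by (\ref{types}), and so contains no open bond.

If an open path from $0$ reaches distance $l\ge1$, the cubes containing its bonds form a $*$--connected set of diameter at least $l-1$ that avoids the sea. For large $N$ this has probability at most $e^{-l}$. The event is local, so (\ref{wolff}) gives the first assertion. It also gives $V^{-1}\sum_x\Gamma_L(x)\to0$. This quantity equals $\langle\tr(M_T-I/N)^2\rangle_L$, and the second assertion follows. \qed

\head{An infrared bound in operator norm.} The usual infrared bound sums over about $N^2$ matrix entries and loses a factor $N$. We avoid this loss by estimating the operator norm.

\begin{lemma}\label{ir}
Let $d\ge3$, let $Q\subset\mathbb{Z}^d$ be finite and nonempty, and put
\[
g_Q=\int\Big||Q|^{-1}\sum_{x\in Q}e^{ik\cdot x}\Big|^2\frac{dk}{\E(k)} .
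\]
For all $N$ and $\beta>0$,
\[
\limsup_{L\to\infty}\langle\|M_Q-M_T\|\rangle_L\le5\sqrt{g_Q/\beta}.
\]
\end{lemma}

\noindent\textit{Proof of lemma.} The weight in (\ref{model}) is proportional to $\exp(-\frac{n\beta}2\sum_{xy}\tr(P_x-P_y)^2)$. Gaussian domination \cite{FSS} states that, for Hermitian $H$ and real $\chi$ with $\sum_x\chi_x=0$,
\[
\Big\langle\exp\sum_x\chi_x\tr HP_x\Big\rangle_L\le\exp\Big(\frac{\tr H^2}{2n\beta}\,(\chi,(-\Delta)^{-1}\chi)\Big).
\]
Take $\chi=\mathbf 1_Q/|Q|-1/V$, and let $H$ be a multiple of $ee^*$ for a unit vector $e$. Then $e^*(M_Q-M_T)e$ is subgaussian with variance parameter $(g_Q+o(1))/(n\beta)$.

The unit sphere has a $\frac14$--net of at most $9^n$ points. The norm of a Hermitian matrix is at most twice the largest modulus of its quadratic form on this net. The standard bound for the mean of a maximum of subgaussian variables now gives the estimate
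\[
2\sqrt{2\ln(2\cdot9^n)\,g_Q/(n\beta)}\le5\sqrt{g_Q/\beta}.
\]
\qed

\head{Proof of (b).} We prove the bound with $3\varepsilon$ in place of $\varepsilon$, for $\varepsilon<1$. Choose $\bar\beta>1$ with $5\sqrt{g/\bar\beta}\le\varepsilon$. For $\beta\ge\bar\beta$ the result follows from Lemma \ref{ir} with $Q=\{0\}$, because $\|P_0\|=1$.

Let now $\beta_N<\beta\le\bar\beta$, with $N$ so large that $\beta_N>1/d$. Put $t=t_+(\beta)$ and $j=2\beta t$. Then $j>1/d>g$ and $1-m(\beta)=g/j$. Let $Q=\{1,\dots,R-1\}^d$. Since $g_Q\to0$ as $R\to\infty$, we can fix $R\ge4$, a power of $2$, with $5\sqrt{dg_Q}\le\varepsilon$.

Let $A$ be the event that
\[
|t_b-t|\le\delta'\ \text{ on all bonds of }[0,R]^d,\qquad\|M_Q\|\le m(\beta)-\varepsilon .
\]
We claim that, for small $\delta'$, $\limsup_L\mathfrak z(A)\to0$ as $N\to\infty$, uniformly in $\beta$.

Suppose $A$ occurs in every block, and divide this event into cells as in Lemma \ref{bounds}. In a cell put $q_b=j\,\overline{c_b^0}/|c_b^0|$. The last term of (\ref{square}) is then at most $\beta(\delta'+1/n)^2$. For $\mu\in(0,1)$ let $W=(2dj+\mu)I-q$. On scalar functions,
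\[
(\psi,W\psi)=j\sum_{xy}\big|\psi_x-(q_{xy}/j)\psi_y\big|^2+\mu\|\psi\|^2 .
\]

Fix a spanning tree of $Q$, and let $\gamma>0$ be the spectral gap of its Laplacian. In each translate of $Q$ in the tiling, choose numbers $\upsilon_x$ of modulus one with $\upsilon_x=(q_{xy}/j)\upsilon_y$ along the tree. Let $\Pi$ project onto the functions that are supported on these translates and orthogonal to $\upsilon$ in each of them. Keeping only tree bonds, we find $W\ge j\gamma\Pi$. With $\eta=\varepsilon/4$ and $h=\eta\gamma/d$, it follows that
\[
W-h\Pi\ge(1-\eta)W .
\]

The translates of $Q$ contain $\vartheta V$ sites, where $\vartheta=(1-1/R)^d$. The Gram matrix of the spins in $Q$ has norm $|Q|\,\|M_Q\|$. So $|\sum_{x\in Q}\bar\upsilon_xs_x|^2\le|Q|^2\|M_Q\|$, and on the cell
\begin{equation}\label{gain}
(s,\Pi s)\ge\vartheta V(g/j+\varepsilon).
\end{equation}
By (\ref{dia}), $W^{-1}_{xx}\le g/j$ for large $L$. Concavity of $\ln\det$ then gives
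\begin{equation}\label{loss}
\ln\det(W-h\Pi)\ge\ln\det W-h\tr\Pi(W-h\Pi)^{-1}\ge\ln\det W-\frac{h\vartheta Vg}{(1-\eta)j}.
\end{equation}

Write $(s,Ws)=(s,(W-h\Pi)s)+h(s,\Pi s)$. Use (\ref{gain}) on the second term, and apply (\ref{gauss}) to $W-h\Pi$. Then use (\ref{loss}), (\ref{dia}), and the fact that the minimum in (\ref{f}) is at $\mu=0$ because $j>g$. For large $L$ we obtain
\[
\frac{\ln Z_\beta(\text{cell})}{nV}\le d\varphi_\beta(t)+\mu+d\beta\Big(\delta'+\frac1n\Big)^2-\frac{h\vartheta}2\Big(\varepsilon-\frac\eta{1-\eta}\Big)+\frac{C\ln n}n .
\]
Here $\varphi_\beta(t)\le p_\infty(\beta)$ and $\eta/(1-\eta)\le\varepsilon/3$. Choose $\mu$ and $\delta'$ small compared with $h\vartheta\varepsilon$. Summing over the cells and using the lower bound of Lemma \ref{bounds} proves the claim.

Finally choose $\delta$ in Section \ref{DE} so small that $|t_b-t_+(\beta)|\le\delta'$ in every cube of type 1. This is possible by Proposition \ref{hom}(b) and the uniform continuity of $t_+$. By (\ref{types}), in a torus state all $R^d$ cubes of the block have type 1, except with probability at most $R^dK_d\rho$. Since $\PP_L(A)\le\mathfrak z(A)$, we get for large $N$
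\[
\liminf_L\langle\|M_Q\|\rangle_L\ge m(\beta)-2\varepsilon .
\]
Lemma \ref{ir} and the choice of $R$ complete the proof. \qed

\section{Conclusions and Final Remarks}\label{CR}

The first--order transition of the $N=\infty$ solution is present in the $RP^{N-1}$ and $CP^{N-1}$ models for all large finite $N$ and every $d\ge2$, as predicted in \cite{TS}. In $d=2$ the energy jumps although the continuous symmetry cannot be broken. In $d\ge3$ the system passes at a single temperature from exponential decay to long--range order.

Inequality (\ref{tension}) also accounts for the observation that motivated the conjecture of \cite{SS}. The cost of an interface comes from plaquettes. A chain has none, so a transition of its $N=\infty$ solution carries no such cost. On $\mathbb{Z}^d$ with $d\ge2$, a cube that mixes the two phases costs an amount of order $N$.

The results have three limitations. The threshold in $N$ comes from compactness and is not explicit, and the Lebwohl--Lasher case $N=3$ is not reached. In $d=2$ we say nothing about the decay of correlations for $\beta>\beta_N$. Lastly, Theorem \ref{griffiths} concerns $N=\infty$ only and does not give the second Griffiths inequality for finite $N\ge3$.

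\end{document}
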